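\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\e{\varepsilon}
\newcommand\Ba{\mathcal B}
\newcommand\Cc{\mathcal C}
\newcommand\JJ{\mathbf J}
\newcommand\lsim{\lesssim}
\newcommand\gsim{\gtrsim}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}
\newcommand\step[1]{\medskip\noindent{\it #1}}

\begin{document}
\title[Local scaling and surface dimension in type-I superconductors]{Local scaling laws and the dimension $8/5$ for Ginzburg--Landau minimizers in type-I superconductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study minimizers of the three-dimensional Ginzburg--Landau energy for a type-I superconducting slab in a small perpendicular field. We determine the scaling of their energy within distance $t$ of the surface, for all $t$ between a material length and the thickness of the slab. It grows like $t^{3/7}$ up to a crossover depth, and follows Landau's law $t^{1/3}$ beyond it. On the corresponding range of horizontal scales, the flux through the surface is $8/5$-dimensional. This dimension was predicted by Conti, Otto and Serfaty, and has so far been studied in reduced transport models. Our estimates hold for the full functional, for every $\kappa<1/\sqrt2$, uniformly in the applied field and in the size of the sample.
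\end{abstract}
\maketitle

\section{Introduction}
A superconducting plate cannot expel a perpendicular magnetic field. If the material is of type I, the flux crosses the plate in normal domains, separated by thin walls from the superconducting phase. Walls cost energy, and so does a nonuniform field outside the plate. Landau \cite{Lan} concluded that the domains should split repeatedly as they approach the surface. His prediction concerns the ground state at each depth. So does the question of what one should see on the surface, which is the part accessible to experiment. In this paper we answer both questions, at the level of scaling, within Ginzburg--Landau theory.

Let $Q_L$ be the square of side $L$ with periodic boundary conditions, and $Q_{L,T}:=Q_L\times(0,T)$. The state is described by a complex order parameter $u$ and a vector potential $A$, of class $H^1_{\rm loc}$ and periodic up to gauge transformations. We write $\rho:=|u|^2$, $B:=\nabla\times A$ and $\nabla_A:=\nabla-iA$. The energy is
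\begin{equation}\label{GL}
E_{\rm GL}[u,A]:=\int_{Q_{L,T}}\Big[(1+\sigma)|\nabla_Au|^2+\frac14(1-\rho)^2\Big]dx+\int_{Q_L\times\R}|B-be_3|^2dx,
\end{equation}
where $1+\sigma=1/(\kappa\sqrt2)$ and $\kappa$ is the Ginzburg--Landau parameter. Up to a factor this is the functional of \cite{COS}, with lengths measured in units of $(\kappa\sqrt2)^{-1/2}$ and fields in units of $\kappa\sqrt2$. Type-I materials are those with $\sigma>0$. The critical field is $1/2$, the flux quantum is $2\pi$, and the total flux is $m:=bL^2$.

The minimal energy is well understood. Choksi, Kohn and Otto \cite{CKO} and Choksi, Conti, Kohn and Otto \cite{CCKO} found its scaling in a sharp-interface model. Conti, Otto and Serfaty \cite{COS} proved that, for $\kappa\le1/2$, small $b$ and large $T$ and $L$,
\begin{equation}\label{global}
\min E_{\rm GL}-(b-b^2)L^2T\sim L^2\min\{bT^{3/7},\,b^{2/3}T^{1/3}\}.
\end{equation}
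Their upper bound uses branched patterns. However, \eqref{global} gives little information on a minimizer at depths $t\ll T$, where only a small part of the energy is expected to lie. On the basis of their constructions, they conjectured that the flux on the surface has dimension $8/5$. The conjecture is recorded in \cite{DGR}.

Later work has concentrated on branched transport models, in which flux tubes are replaced by weighted curves. Conti, Goldman, Otto and Serfaty \cite{CGOS} derived such a model from \eqref{GL} in a regime with uniform surface flux. For its variant with free surface flux, De Philippis, Goldman and Ruffini \cite{DGR} reduced the conjecture to a local energy bound with exponent $3/7$, and proved that bound with exponent $1/3$. Further dimension bounds are due to Cosenza, Goldman and Koser \cite{CGK} and to Cosenza, Goldman and Otto \cite{CGO}. Recently Lei and Yang \cite{LY} proved the exponents $3/7$ and $8/5$ in the half-space transport model of \cite{CGO}. Local bounds with exponent $1/3$ are known in sharp-interface models of martensites \cite{KM,Con} and of ferromagnets \cite{Vie,RR}. To our knowledge no local scaling law was known for minimizers of \eqref{GL}. Convergence to a reduced model would not suffice to prove one on all scales, since it controls the energy only up to a small fraction of the total.

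We measure the energy within distance $t$ of the surface, with its bulk value removed, by
\[
I(t):=\int_{Q_L\times(0,t)}\Big[(1+\sigma)|\nabla_Au|^2+\frac14(1-\rho)^2+|B|^2\Big]dx-mt .
\]
The surface flux is $\mu:=B_3(\cdot,0)$. We fix a smooth radial probability density $k$ supported in the unit disc, and set $k_r:=r^{-2}k(\cdot/r)$ and $\mu_r:=k_r*\mu$. Thus $r^2\mu_r(x')$ is a smoothed flux through the disc of radius $r$ around $x'$. Finally, let
\[
\e(t):=\min\{t^{-4/7},\,b^{-1/3}t^{-2/3}\},\qquad r_*:=\min\{T^{5/7},\,b^{-5/2}\}.
\]

\begin{theorem}\label{main}
For every $\kappa\in(0,1/\sqrt2)$ there is $C_0$ with the following property. Assume
\[
0<b\le 1/C_0,\qquad T\ge C_0,\qquad m=bL^2\in2\pi\Z,\qquad m\ge C_0\,\e(T)^{-2},
\]
and let $(u,A)$ be any minimizer of $E_{\rm GL}$.
\begin{enumerate}
\item[(i)] For all $t\in[C_0,T/2]$,
\[
I(t)\sim\int_{Q_L\times(t/2,t)}\rho(1-\rho)^2dx\sim mt\e(t)=L^2\min\{bt^{3/7},\,b^{2/3}t^{1/3}\}.
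\]
\item[(ii)] For all $r\in[C_0,r_*]$,
\[
\int_{Q_L}\mu_r^2\,dx'\sim m\,r^{-2/5}.
\]
Moreover, for every $\eta>0$ there are $M$ and $r_0$, depending only on $\kappa$ and $\eta$, such that for all $r\in[r_0,r_*]$
\[
\Big|\int_{\Omega_r}\mu_r\,dx'-m\Big|\le\eta m,\qquad\text{where }\ \Omega_r:=\{M^{-1}r^{8/5}\le r^2\mu_r\le Mr^{8/5}\}.
\]
\end{enumerate}
The implicit constants depend only on $\kappa$.
\end{theorem}

The theorem is obtained by combining Theorem \ref{lower}, Proposition \ref{apriori} and Theorem \ref{upper}. The last assumption on $m$ leaves room for one branching tree per period. There is no upper bound on $L$ or $T$.

The function $\rho(1-\rho)^2$ detects the walls, and the normal phase in the layer $(t/2,t)$ has volume of order $mt$. Hence (i) says that the mean width of the normal domains at depth $t$, defined as volume over wall area, is of order $\max\{t^{4/7},b^{1/3}t^{2/3}\}$. Every minimizer therefore refines down to the microscopic scale, following Landau's law at depths larger than $b^{-7/2}$ and a different law closer to the surface.

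Since $\mu$ is a function, a fractal dimension can only refer to a range of scales. Part (ii) shows that the correlation dimension is $8/5$ on the range $[C_0,r_*]$, and that on each of these scales nearly all the flux is found in discs which carry flux of order $r^{8/5}$. This holds in both regimes of \eqref{global}. For $r\ge b^{-5/2}$ the proof gives $\int\mu_r^2\sim bm$, which corresponds to dimension two. Our statements concern horizontal averages and typical discs. We do not claim bounds at every point, as obtained in \cite{LY} for the reduced model.

The main step is a differential inequality for the energy near the surface. As in \cite{KM,DGR}, it comes from equipartition of the energy and a comparison with straight flux lines. To gain the exponent $3/7$ we regroup the flux into tubes at random, so that the expected surface flux is close to a mollification of $\mu$. The comparison has to reproduce both the wall energy and the transport energy with constants close to one. For \eqref{GL} this is the essential difficulty: tubes have a volume, their flux is quantized and may be negative, and the energy of a thin tube is not known. We reuse the cross-sections of the minimizer itself, and move them along an optimal transport plan, which keeps them apart. Where tubes meet we use a variant of the self-dual vortex equation \cite{JT}. We also need to know beforehand that the normal phase is dilute everywhere near the surface. This follows from a large-scale regularity argument based on a thin obstacle problem.

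Section \ref{secpre} collects preliminary facts. In Section \ref{seclow} we show that the upper bounds in Theorem \ref{main} imply the rest of it. Section \ref{secapr} contains the a priori bounds, and Section \ref{secup} the constructions and the proof of the upper bounds.

\section{Preliminaries}\label{secpre}
\subsection{Notation}
Primes denote horizontal components, $\nabla^\perp:=(-\partial_2,\partial_1)$, $s_\pm:=\max\{\pm s,0\}$, and $\avg$ is the mean value. Discs are denoted by $D_r$ and balls by $\Ba_R$. The constants $c$, $C$ and those in $\lsim$, $\sim$ depend only on $\kappa$ and on the fixed kernel $k$. They do not depend on $C_0$, which is chosen last. The horizontal scale associated with the depth $t\ge1$ is $r(t):=t\e(t)^{1/2}$. We shall use
\begin{equation}\label{scales}
\frac{r(t)^2}t=t\e(t)\ge t^{1/3},\qquad \frac1{(\e(t)r(t))^2}=\max\{t^{-2/7},b\}=\max\{r(t)^{-2/5},b\}.
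\end{equation}
The assumption on $m$ implies $L\ge C_0^{1/2}r(T)$ and $L\ge T^{2/3}$.

Sobolev norms on $Q_L$ are homogeneous. For $f$ with mean $b$ we set
\[
X(f):=\|f-b\|_{H^{-1/2}}^2=L^2\sum_{\xi\ne0}|\xi|^{-1}|\hat f(\xi)|^2 .
\]
This is the least value of $\int_{\{x_3<0\}}|B-be_3|^2$ among divergence-free fields with normal trace $f$. It is attained by the curl-free one.

\subsection{Horizontal and vertical energy}
Let $j:=\mathrm{Re}(-i\bar u\nabla_Au)$ and $V:=\nabla\times j+\rho B$. If $u=\rho^{1/2}e^{i\theta}$ then $V=\nabla\rho\times(\nabla\theta-A)$. Hence $|V|\le|\nabla_Au|^2$ and $|V_3|\le|\nabla'_Au|^2$. We define
\begin{align*}
g_h&:=(1+\sigma)|\nabla_A'u|^2+\tfrac14(1-\rho)^2+B_3^2,\qquad e_v:=(1+\sigma)|(\nabla_Au)_3|^2+|B'|^2,\\
e_h&:=(1+\sigma)|\nabla_A'u|^2-V_3+\big(B_3-\tfrac12(1-\rho)\big)^2,
\end{align*}
and $g:=g_h+e_v$, $e:=e_h+e_v$. The Bogomolny splitting used in \cite{COS} reads
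\begin{equation}\label{split}
\begin{gathered}
g_h=e_h+B_3+\nabla'\times j',\qquad g_h\ge|B_3+\nabla'\times j'|,\\
e_h\ge\sigma|\nabla'_Au|^2+\big(B_3-\tfrac12(1-\rho)\big)^2.
\end{gathered}
\end{equation}
Let $P(t)$ and $K(t)$ be the integrals of $e_h$ and $e_v$ over $Q_L\times\{t\}$. Every section carries the flux $m$. Therefore $I(t)=\int_0^t(P+K)$ and $E_{\rm GL}=(b-b^2)L^2T+E$, where $E$ is the sum of $I(T)$ and of the integral of $|B-be_3|^2$ outside the slab.

From now on $(u,A)$ is a minimizer as in Theorem \ref{main}. The upper bound in \eqref{global} is part of \cite[Theorem 1.1]{COS}, whose hypotheses hold for $\kappa=1/2$ if $C_0$ is large. The densities $e$ for different $\sigma>0$ are comparable, so for every $\kappa<1/\sqrt2$
\begin{equation}\label{Eglob}
E\lsim mT\e(T)\le L^2T^{1/3}.
\end{equation}
By truncation $\rho\le1$. The field is curl-free outside the slab. Inside, the pair is smooth in a suitable gauge and solves
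\begin{equation}\label{EL}
\nabla\times B=(1+\sigma)j,\qquad -(1+\sigma)\nabla_A^2u=\tfrac12(1-\rho)u .
\end{equation}
The first equation holds on $\R^3$ with $j$ extended by zero, so $B\in H^1_{\rm loc}(\R^3)$.

\begin{lemma}\label{equi}
For $t\in(0,T)$ one has $|P(t)-K(t)|\lsim m\e(T)$.
\end{lemma}
\begin{proof}
Transporting the pair by an increasing diffeomorphism $\phi$ of $[0,T]$ changes $I(T)$ into $\int_0^T(\phi'P+K/\phi')$, and leaves the exterior field unchanged. Hence $P-K$ is constant, and its modulus is at most $E/T$.
\end{proof}

\subsection{Slices}
A \emph{slice} is a pair $(u,A')$ on $Q_L$, periodic up to gauge, with $|u|\le1$ and flux $m$. We associate to it $P:=\int e_h=\int g_h-m$ and $\Pi:=\int\rho(1-\rho)^2$. The slice is \emph{bounded} if $|B_3|+|\nabla_A'u|\lsim1$.

For $20\le r\le L$, a \emph{grid of size $r$} is a partition of $Q_L$ into equal squares, called cells, with side in $[r/2,r]$. We subdivide the cells dyadically down to squares with side in $[10,20]$, called pixels. We denote by $Z$ the union of the closed pixels which meet $\{\rho\le1/2\}$.

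\begin{lemma}\label{slice}
Every slice obeys $\Pi+\int\rho B_3^2\lsim P$. If it is bounded, then at most $C\Pi$ pixels meet $\{\rho=1/2\}$, $|Z|\lsim m+P$, and the squares $Q$ of the subdivision with a given side $s$ satisfy
\begin{equation}\label{roots}
\sum_Q|Z\cap Q|^{1/2}\lsim\Pi+\frac{m+P}s .
\end{equation}
\end{lemma}
\begin{proof}
As in \cite{COS}, we test $\rho B_3=V_3-\nabla'\times j'$ with $1-\rho$ and obtain $\int\rho(1-\rho)B_3\lsim P$. The first claim follows by expanding $\rho(B_3-\frac12(1-\rho))^2\le e_h$.

On a bounded slice $\rho$ is Lipschitz. Each pixel which meets $\{\rho=1/2\}$ therefore contributes at least $c$ to $\Pi$, and each pixel of $Z$ contributes at least $c$ to $\int g_h$. In particular $Z$ has perimeter at most $C\Pi$. Finally, $|Z\cap Q|^{1/2}\lsim\mathrm{Per}(Z;Q)+|Z\cap Q|/s$ by the relative isoperimetric inequality.
\end{proof}

\subsection{Flux lines}
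We use Smirnov's decomposition \cite{Smi,PS} in the following form. Let $\JJ$ be a compactly supported vector measure on $\R^3$ or $Q_L\times\R$ whose divergence is a finite measure. Then $\JJ$ is the sum of a divergence-free measure, called the cycle, and of a superposition of oriented rectifiable arcs. There is no cancellation: the total variations add up to $|\JJ|$, and the initial and final points of the arcs are distributed according to $(\Div\JJ)_+$ and $(\Div\JJ)_-$. We call the measure of a family of arcs its \emph{weight}, and the total variation of a part of $\JJ$ its \emph{mass}.

Fix a smooth nondecreasing function $\vartheta$ with $\vartheta=0$ on $[0,1/4]$ and $\vartheta=1$ on $[1/2,1]$. The field
\[
J:=B+\nabla\times\big(\vartheta(\rho)j/\rho\big)=(1-\vartheta(\rho))B+\vartheta'(\rho)V
\]
is divergence-free in the slab, vanishes where $\rho>1/2$, and obeys $|J|\lsim g$. For $\delta\in(0,1]$ and $v\in\R^3$ we introduce the transport cost
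\[
\Cc_\delta(v):=\max_{y\in\R^2,\ |y|\le\delta}\big(y\cdot v'-\tfrac12|y|^2v_3\big).
\]
It is nonnegative, convex and one-homogeneous, and its integral is additive along Smirnov's decomposition. If $v_3>0$, then $\Cc_\delta(v)=|v'|^2/(2v_3)$ for $|v'|\le\delta v_3$, and $\Cc_\delta(v)\ge\delta|v'|/2$ otherwise. Taking $|y|=\delta$ one finds
\begin{equation}\label{length}
|v|\le6\delta^{-2}\Cc_\delta(v)+2v_3 .
\end{equation}

\begin{lemma}\label{lines}
If $0<\delta\le\eta\le1$, then $\Cc_\delta(J)\le(1+\eta)|B'|^2+C\delta\,(e+\rho(1-\rho)^2)$. Further, there is $t_0\in(2,3)$ such that
\[
\|J_3(\cdot,t_0)-\mu\|_{H^{-1}}^2\lsim I(3),\qquad\|J_3(\cdot,t_0)\|_{L^1}\lsim m+I(3).
\]
\end{lemma}
\begin{proof}
The term with $V$ contributes at most $C\delta e$. By Young's inequality,
\[
\Cc_\delta(B)-(1+\eta)|B'|^2\le\frac{\delta^2}2\Big(\frac1{2(1+\eta)}-B_3\Big)_+\lsim\frac{\delta^2}\eta\Big(\frac12-B_3\Big)^2 ,
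\]
and $(\frac12-B_3)^2\lsim e_h+\rho(1-\rho)^2$ where $\rho\le1/2$. For the second part, choose $t_0$ with $(P+K)(t_0)\le I(3)$ and write $J_3(\cdot,t_0)-\mu=\nabla'\times(\vartheta j'/\rho)-\Div'\int_0^{t_0}B'dx_3$.
\end{proof}

\section{Lower bound}\label{seclow}
In this section we assume the following three estimates, which are proved in Sections \ref{secapr} and \ref{secup}:
\begin{gather}
|B|+|\nabla_Au|\lsim1\quad\text{for }2\le x_3\le T-2,\label{sup}\\
I(t)\lsim mt\e(t)\quad\text{for }1\le t\le T,\label{U1}\\
\|\mu_r\|_{L^2}^2\lsim m\max\{r^{-2/5},b\}\quad\text{for }r\ge C.\label{U2}
\end{gather}
If a section contains few walls, its flux is concentrated in few cells. By \eqref{U1} the flux cannot spread far before it reaches the surface, and by \eqref{U2} it cannot be too concentrated there.

\subsection{Concentration of the flux}
\begin{lemma}\label{conc}
Let $6\le t\le T/2$ with $P(t)\le m$. Let $\max\{20,r(t)\}\le r\le L$ and $\Lambda\ge1$. Then $\mu_r=f_0+f_1+f_2$, where $f_0\ge0$ vanishes outside a set $\Sigma$, $\int f_2=0$, and
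\[
|\Sigma|\lsim\frac{\Lambda r^2}m\Big(\Pi(t)+\frac mr\Big)^2,\quad
\|f_1\|_{L^1}\lsim m\Big(\frac1\Lambda+\frac{r(t)^2}{r^2}+\e(t)^{1/2}\Big),\quad
\|f_2\|_{L^2}^2\lsim\frac m{r^2}.
\]
\end{lemma}
\begin{proof}
We take $f_2:=k_r*(\mu-J_3(\cdot,t_0))$ and use Lemma \ref{lines}. On the slice at depth $t$ fix a grid of size $r$, and let $S$ be the sum \eqref{roots} over its cells. Call a cell $Q$ heavy if $|Z\cap Q|^{1/2}\ge m/(\Lambda S)$. There are at most $\Lambda S^2/m$ heavy cells. The other cells contain a part of $Z$ of area at most $m/\Lambda$, so by \eqref{sup} the integral of $|J_3|$ over them is at most $Cm/\Lambda$.

Decompose $J$ on $Q_L\times(t_0,t)$. Its $\Cc_1$-cost is at most $Cmt\e(t)$ by Lemma \ref{lines}. Consider the arcs which run from depth $t_0$ to a heavy cell at depth $t$, with horizontal displacement at most $r$. Let $f_0$ be the convolution of $k_r$ with the distribution of their initial points. It vanishes at distance larger than $2r$ from the heavy cells.

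The remaining arcs with an end at depth $t_0$ produce $f_1$. Those ending in a cell which is not heavy have weight at most $Cm/\Lambda$. Those which cross the layer forwards with displacement larger than $r$ have weight at most $Cmt\e(t)(t/r^2+1/r)$. Those which cross it backwards have weight at most $Cm\e(t)$. Finally, the arcs with both ends at depth $t_0$ have mass at most $Cmt\e(t)$ by \eqref{length}, and contribute at most $Cmt\e(t)/r$ to $\|f_1\|_{L^1}$. It remains to note that $t\e(t)/r\le\e(t)^{1/2}$.
\end{proof}

\subsection{Proof of the lower bound}
\begin{theorem}\label{lower}
The estimates \eqref{sup}, \eqref{U1} and \eqref{U2} imply Theorem \ref{main}.
\end{theorem}
\begin{proof}
(i) Let $t$ be large and $P(t)\le m$. Apply Lemma \ref{conc} with $r=\Lambda r(t)$, where the constant $\Lambda$ is so large that $\|f_1\|_{L^1}\le m/4$. We have $r\le L$ if $C_0$ is large. By \eqref{U2} and \eqref{scales},
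\[
\frac m2\le\int_\Sigma(\mu_r-f_2)\lsim|\Sigma|^{1/2}\frac{m^{1/2}}{\e(t)r(t)}\lsim\frac1{\e(t)}\Big(\Pi(t)+\frac m{r(t)}\Big).
\]
Since $\e(t)r(t)$ is large, $\Pi(t)\gsim m\e(t)$. By \eqref{U1}, the condition $P\le m$ holds on at least half of any interval $(t/2,t)$ with $t$ large. Together with $\Pi\lsim P$ this proves (i).

(ii) Let $\Lambda\ge2$, and let $r\le r_*$ be large in terms of $\Lambda$. Then $t_1:=(r/\Lambda)^{7/5}\le\min\{T/2,b^{-7/2}\}$. Choose $t\in(t_1/2,t_1)$ with $P(t)\lsim m\e(t)$. Lemma \ref{conc} gives $|\Sigma|\le C_\Lambda mr^{2/5}$ and $\|f_1\|_{L^1}\lsim m/\Lambda$. From \eqref{U2} we get $|\Omega_r|\lsim M^2mr^{2/5}$ and
\[
\int_{\Sigma\setminus\Omega_r}\mu_r\le\frac{|\Sigma|\,r^{-2/5}}M+\frac{r^{2/5}}M\int\mu_r^2\le\frac{C_\Lambda m}M .
\]
Moreover $\|\mu_r-f_0\|_{L^1(\Sigma\cup\Omega_r)}\le Cm/\Lambda+C_{\Lambda,M}\,mr^{-4/5}$. Since $f_0\ge0$ and $|\int_\Sigma f_0-m|\lsim m/\Lambda$, the assertion on $\Omega_r$ follows by choosing first $\Lambda$, then $M$, and then $r_0$. With $\eta=1/2$ it implies $\int\mu_r^2\gsim mr^{-2/5}$.
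\end{proof}

\section{A priori bounds}\label{secapr}
For large $L$ the bound \eqref{Eglob} does not exclude large normal regions or strong stray fields near a part of the surface. We exclude them by comparison with a relaxed problem of Kohn--Strang type \cite{KS}. Errors which are small by some power of the scale will be sufficient.

In this section balls are centred on $\{x_3=0\}$, and $\Ba_R^\pm:=\Ba_R\cap\{\pm x_3>0\}$. Outside the slab we set $g:=|B|^2$, $W(B):=|B|^2$ and $F(H):=|H|^2$. Inside we set
\[
W(B):=|B|+(|B|-\tfrac12)_+^2,\qquad F(H):=(|H|^2-\tfrac14)_+ .
\]
Then $0\le W(B)-|B|^2\le1/4$ and $W(B)=\sup_H(2B\cdot H-F(H))$. The defect
\[
\Gamma(B,H):=W(B)+F(H)-2B\cdot H
\]
equals $|B-H|^2$ outside the slab, and is at least $|B|-2B\cdot H$ inside. In both cases
\begin{equation}\label{gap}
\Gamma(B,H)\ge\big((|B|-\tfrac12)_+-(|H|-\tfrac12)_+\big)^2 .
\end{equation}
Finally, \eqref{EL} gives $-\Delta B=(1+\sigma)(V-\rho B)$ in the slab, and hence
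\begin{equation}\label{kato}
\Delta|B|\ge(1+\sigma)(\rho|B|-|\nabla_Au|^2).
\end{equation}

\subsection{The relaxed problem}
\begin{lemma}\label{relax}
Let $1\le S\le L/4$, and let $\tilde B\in L^2_{\rm loc}$ be divergence-free with $\tilde B=B$ outside $\Ba_S$. Then
\begin{equation}\label{crude}
\int_{\Ba_S}g\le\int_{\Ba_S}|\tilde B|^2+CS^2\min\{S,T\}.
\end{equation}
If $\avg_{\Ba_S}(|B|^2+|\tilde B|^2)\lsim1$ then, with $\gamma_0:=1/20$,
\begin{equation}\label{almost}
\int_{\Ba_S}|g-W(B)|\lsim S^{3-\gamma_0},\qquad\int_{\Ba_S}W(B)\le\int_{\Ba_S}W(\tilde B)+CS^{3-\gamma_0}.
\end{equation}
\end{lemma}
\begin{proof}
Replace $|u|$ by $\min\{|u|,\dist(\cdot,\Ba_S)\}$, keeping the phase. This costs at most $CS^2$ outside the ball. The field $\tilde B-B$ has a potential supported in the closed ball, which we add to $A$. Since $\int B_3$ is unchanged, minimality gives \eqref{crude}.

We improve this competitor, assuming that $S$ is large. Let $\tilde A$ be a potential of $\tilde B$ in the ball with $\int|\nabla\tilde A|^2\lsim S^3$, and let $s:=S^{9/10}$. Among the outermost $S^{\gamma_0}$ shells of width $3s$ there is one on which $\int|\nabla\tilde A|^2\lsim S^{3-\gamma_0}$. Across this shell we interpolate between $\tilde A$ and its mollification on the scale $s$. By Jensen's inequality the mollified field $\tilde B_s$ satisfies $\int W(\tilde B_s)\le\int W(\tilde B)+CsS^2$.

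Divide the region enclosed by the shell into cubes of side $S^{1/2}$. On each of them $\tilde B_s$ differs from a constant $B_0$ by at most $CS^{1/2}S^{3/2}s^{-5/2}=CS^{-1/4}$. Consider a full cube inside the slab with $|B_0|<1/2$. Take a laminate of period $S^{1/4}$ and mean $B_0$, with layers parallel to $B_0$, which alternates between the value $0$ and a value of modulus $1/2$. It differs from $\tilde B_s$ by the curl of a field bounded by $CS^{1/4}$. We add this field to the potential, cut off within distance $S^{1/4}$ of the boundary of the cube. In each of the convex layers where the magnetic field now vanishes the potential is a gradient $\nabla\theta$. There we set $u:=\min\{1,d\}e^{i\theta}$, with $d$ the distance to the boundary of the layer. The mean energy of the cube becomes $|B_0|+O(S^{-1/4})$. In the other full cubes it is already $\avg W(\tilde B_s)+O(S^{-1/4})$. The rest of the ball has volume at most $CS^{3-\gamma_0}$. Therefore
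\begin{equation}\label{gW}
\int_{\Ba_S}g\le\int_{\Ba_S}W(\tilde B)+CS^{3-\gamma_0}.
\end{equation}

In the slab, $g-W(B)\ge(1+\sigma)|\nabla_Au|^2-\rho|B|$ and $g-W(B)\ge-1/4$. Let $\zeta$ be a cutoff function for the intersection of the ball with the slab, with transition width $S^{1/2}$. By \eqref{kato}, $\int\zeta\rho|B|\le\int\zeta|\nabla_Au|^2+CS^2$. Thus \eqref{gW} with $\tilde B=B$ gives $\sigma\int\zeta|\nabla_Au|^2\lsim S^{3-\gamma_0}$. The same bound follows for $\int\zeta\rho|B|$, and then for $\int(g-W(B))_-$. Together with \eqref{gW} this proves \eqref{almost}.
\end{proof}

\begin{lemma}\label{dual}
Let $1\le S\le L/4$ and $\avg_{\Ba_S}|B|^2\lsim1$. There is $\varphi\in H^1(\Ba_S)$ such that
\begin{gather*}
\int_{\Ba_S}\Gamma(B,\nabla\varphi)\lsim S^{3-\gamma_0},\\
\sup_{\Ba_{S/2}}(|\nabla\varphi|-\tfrac12)_+^2\lsim\avg_{\Ba_S}(|B|-\tfrac12)_+^2+S^{-\gamma_0},
\end{gather*}
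and $\Delta\varphi=\Div G$, where $|G|\lsim1$ and $G$ vanishes outside the slab.
\end{lemma}
\begin{proof}
For small $\lambda>0$, let $f_\lambda$ be the mollification of $(|H|^2-\frac14)_+$ on the scale $\lambda$. Let $\zeta\in C_c^\infty((0,T);[0,1])$ equal one on $(\lambda,T-\lambda)$, and set
\[
F_\lambda(x,H):=|H|^2+(1-\lambda)\zeta(x_3)\big(f_\lambda(H)-|H|^2\big).
\]
This integrand is smooth, and uniformly convex in $H$ with bounded Hessian. Hence the minimizer $\varphi$ of $\int_{\Ba_S}(F_\lambda(\nabla\varphi)-2B\cdot\nabla\varphi)$ is smooth in the interior. The field $\tilde B:=\frac12D_HF_\lambda(\nabla\varphi)$ is divergence-free, has the normal trace of $B$, and has bounded mean square. We take $G:=\nabla\varphi-\tilde B$.

We have $\int\tilde B\cdot\nabla\varphi=\int B\cdot\nabla\varphi$. Further, $\int\Gamma(\tilde B,\nabla\varphi)\to0$ as $\lambda\to0$, because $\sup_H|F_\lambda-F|\to0$ in $L^1(\Ba_S)$. The first estimate thus follows from \eqref{almost}. On the open set $\{|\nabla\varphi|>\frac12+\lambda\}$ the function $\varphi$ is harmonic, both inside and outside the slab. Therefore $(|\nabla\varphi|-\frac12-\lambda)_+$ is subharmonic in the whole ball, and \eqref{gap} gives the second estimate.
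\end{proof}

Let $\ell:=\min\{L,T\}$. Taking suprema over all centres on $\{x_3=0\}$, we define
\[
a(R):=\sup\avg_{\Ba_R^-}|B-be_3|,\qquad q(R):=\sup\Big(\avg_{\Ba_R}(|B|-\tfrac12)_+^2\Big)^{1/2}.
\]

\begin{lemma}\label{start}
There is $\gamma_1\in(0,\gamma_0/2)$ such that $a(\ell/4)\lsim\ell^{-\gamma_1}$, and $q(R)\lsim R^{-\gamma_1}$ for $1\le R\le\ell/4$.
\end{lemma}
\begin{proof}
As long as $q(R)\le1$, Lemma \ref{dual} and \eqref{gap} give $q(R/M)\le Cq(R)+C_MR^{-\gamma_0/2}$ for every $M\ge2$. We iterate this with $M^{\gamma_1}\ge2C$. It therefore suffices to bound $a(\ell/4)$ and $q(\ell/4)$ by a negative power of $\ell$. If $L\le T^{1.1}$ this follows from \eqref{Eglob}, which gives $E\lsim\ell^{2.6}$, and from $(|B|-\frac12)_+^2\le e$. Assume now that $L>T^{1.1}$.

For $T\le R\le L/4$ we use \eqref{crude} with the harmonic gradient $\tilde B$ which has the normal trace of $B$. This gives $\avg_{\Ba_R}|B-\tilde B|^2\lsim T/R$. Campanato's iteration, started at $R=L/4$ with \eqref{Eglob}, yields
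\begin{equation}\label{camp}
\avg_{\Ba_R}|B-be_3|^2\lsim T/R .
\end{equation}
Let $N:=T^{\gamma_0/40}$ and $S:=N^{12}T$, so that $S^{3-\gamma_0}\le T^3/N$. Take $\varphi$ from Lemma \ref{dual}. That lemma, \eqref{gap} and \eqref{camp} show that $q(T/4)\lsim N^{-1/2}$.

The Newtonian potential of $\Div(G1_{\Ba_S})$ is bounded by $CT\log N$. It differs from $\varphi-bx_3$ by a harmonic function, whose gradient is at most $CN^{-6}$ on $\Ba_{S/2}$ by \eqref{camp}. Let $\varphi_0(x_3)$ have derivative $1/2$ in the slab and $b$ outside. After adding a constant, $|\varphi-\varphi_0|\lsim T\log N$ on $\Ba_{2N^6T}$. Write $\Gamma_0(B):=\Gamma(B,\nabla\varphi_0)$. This equals $|B-be_3|^2$ outside the slab and $W(B)-B_3$ inside. Since $\Gamma_0(be_3)=0\le\Gamma(be_3,\nabla\varphi)$,
\[
\Gamma_0(B)\le\Gamma(B,\nabla\varphi)+2(B-be_3)\cdot\nabla(\varphi-\varphi_0).
\]
We multiply by a cutoff function, integrate by parts and use \eqref{camp}. This gives
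\begin{equation}\label{cacc}
\int_{\Ba_R}\Gamma_0(B)\lsim TR^2(T/R)^{1/2}\log N\qquad\text{for }T\le R\le N^6T.
\end{equation}

We conclude with a difference quotient argument. Let $R:=N^6T$, and let $y$ be horizontal with $|y|\le NT$. Cutting off a linear stream function gives a horizontal divergence-free field $v$, supported in $\Ba_R$, equal to $y$ on $\Ba_{R/4}$, independent of $x_3$ in the slab, and with $|\nabla^iv|\lsim|y|R^{-i}$ for $i\le2$. Let $B^\pm-be_3$ be the push-forwards of $B-be_3$ by the flow of $v$ at the times $\pm1$. The differentials of these maps are $\mathrm{Id}\pm\nabla v+O(|y|^2/R^2)$, and in the slab they act only on $B'$. There $|B'|^2(1+|B|^{-1})\lsim\Gamma_0(B)$. A change of variables and Taylor's formula give
\[
\int_{\Ba_R}\big(\Gamma_0(B^+)+\Gamma_0(B^-)\big)\le\Big(2+C\frac{|y|^2}{R^2}\Big)\int_{\Ba_R}\Gamma_0(B).
\]
The integral of $W-\Gamma_0$ depends only on the normal trace. We use $\tilde B=(B^++B^-)/2$ in \eqref{almost}. Convexity inside the slab, the parallelogram identity outside, and \eqref{cacc} yield
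\[
\int_{\Ba^-_{R/8}}|B(\cdot+y)-B(\cdot-y)|^2\lsim T^3N^{-1}\log N .
\]
On $\Ba_T^-$ we compare $B$ with $B(\cdot+2y)$ and average over $y$. With \eqref{cacc} for the radius $3NT$ we obtain $\avg_{\Ba_T^-}|B-be_3|^2\lsim N^{-1/2}\log N$.
\end{proof}

\subsection{Decay of the stray field}
Where flux enters the slab, the potential is semiconvex along the surface. We extend this property by the maximum principle, as in the theory of the thin obstacle problem \cite{Caf}.

\begin{lemma}\label{decay}
There is $c>0$ with the following property. Let $S\le\ell/8$ be large, $\theta:=S^{-\gamma_1}$ and $\theta^{1/200}\le R\le c$. Assume that $b+a(h)\le c$ for $RS\le h\le S$. Then
\begin{equation}\label{inner}
\avg_{\Ba^+_{RS/10}}|B|\lsim b+a(RS)+\theta^{1/10}.
\end{equation}
If $R=\theta^{1/200}$, $M\ge C$, and $S$ is large in terms of $M$, then
\begin{equation}\label{outer}
a(RS/M)\lsim(a(RS)+R)\log^2M .
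\end{equation}
\end{lemma}
\begin{proof}
Take $\varphi$ from Lemma \ref{dual} on $\Ba_{2S}$, divide it by $1+C\theta$, and rescale $\Ba_S$ to the unit ball. By Lemma \ref{start} we obtain a function with $\varphi(0)=0$ and
\[
|\nabla\varphi|\le\frac12,\qquad\int_{\Ba_1^+}(|B|-2B\cdot\nabla\varphi)+\int_{\Ba_1^-}|B-\nabla\varphi|^2\lsim\theta .
\]

\step{Step 1: the flux lines are rays.}
Apply Smirnov's decomposition to $B$ on $\Ba_1^+$. The deficit of an arc is its length minus the increment of $2\varphi$ along it. The integral of the deficits and the mass of the cycle are at most $C\theta$. Hence the arcs with deficit larger than $\theta^{1/2}$ have mass at most $C\theta^{1/2}$. Among the others, those with both ends on $\{x_3=0\}$ stay in $\{x_3\lsim\theta^{1/4}\}$. Their mass is at most $C\theta^{1/8}$, since $B$ is bounded in $L^2$. We call the remaining arcs rays.

For $h\in[R,1]$ the mean of $|\nabla\varphi|$ over $\Ba_h^-$ is small. As $\varphi$ is Lipschitz, the oscillation of $2\varphi$ on $\Ba_h^-$ is at most $h/100$. If $y$ and $z$ lie on the same ray, it follows that
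\[
|z|-2|y|-\theta^{1/2}\le|2\varphi(z)|\le z_3+\tfrac1{100}\max\{|z|,R\}.
\]
Consider the rays which meet $\Ba_R$. At each of their ends $z$ on the unit sphere we have $z_3\ge0.98$ and $|2\varphi(z)|\ge0.98$. By the Lipschitz bound, $\varphi$ has the same sign at all these points. It is positive at final points and negative at initial points. Thus all these rays have one end on $\{x_3=0\}$, and all have the same orientation. We assume that they start on $\{x_3=0\}$; otherwise we change the signs of $B$, $\varphi$ and $b$. Let $\varpi$ be the distribution of their initial points. Since $\Div B=0$,
\begin{equation}\label{neumann}
\int_{\Ba_1^-}\nabla\varphi\cdot\nabla\zeta=\int\zeta\,d\varpi+O(\theta^{1/8}\|\nabla\zeta\|_{L^\infty})\qquad\text{for }\zeta\in C^1_c(\Ba_R).
\end{equation}
A ray which meets $\Ba_{R/10}$ starts in $\Ba_{R/2}$, and has length at most $CR$ in $\Ba_{R/10}$. Estimating $\varpi(\Ba_{R/2})$ by \eqref{neumann} proves \eqref{inner}.

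\step{Step 2: second differences.}
Let $R=\theta^{1/200}$, $s:=R^5$ and $\alpha:=a(RS)+R$. For horizontal $y$ with $|y|\le R/10$ write $\Delta_yf:=f(\cdot+y)+f(\cdot-y)-2f$. If a ray runs from $x$ to $z$, then
\[
2\varphi(x\pm y)\ge2\varphi(z)-|z-x\mp y|\ge2\varphi(x)+|z-x|-|z-x\mp y|-\theta^{1/2}.
\]
Hence $\Delta_y\varphi\ge-C(|y|^2+s)$ on the support of $\varpi$.

Reflect $\varphi|_{\Ba_1^-}$ evenly and mollify it on the scale $s$. By \eqref{neumann} the Laplacian of the result is $-2\varpi_s$, where $\varpi_s\ge0$ is the mollification of $\varpi$, up to an error bounded by $C\theta^{1/8}s^{-4}=Cs$. Removing the Newtonian potential of the error, we find a function $v$ with $-\Delta v=2\varpi_s$ on $\Ba_{R-s}$. It differs from the reflection of $\varphi$ by at most $Cs$.

On $\Ba_{R/2}$ the function $\Delta_yv$ is superharmonic outside the support of $\varpi_s$, and it is at least $-C(|y|^2+s)$ on that support. So $(\Delta_yv+C(|y|^2+s))_-$ is subharmonic. Its mean is at most $C(\alpha|y|+s)$. Therefore
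\begin{equation}\label{zyg}
\Delta_y\varphi\ge-C\alpha\max\{|y|,R^4\}\qquad\text{on }\Ba_{R/4}^- .
\end{equation}

\step{Step 3: conclusion.}
By the trace inequality, the mean oscillation of $\varphi$ on $D_{R/2}\times\{x_3\}$ is at most $C\alpha R$ for $-R/2\le x_3\le0$. Average over $|y|\le R/20$ the inequalities \eqref{zyg} at the points $x$ and $x+y$. They bound $\varphi(x)$ from above and from below, and show that $\varphi$ oscillates by at most $C\alpha R$ on each horizontal section of $\Ba^-_{R/8}$. For $|y|\ge R^4$ we rewrite \eqref{zyg} as
\[
\varphi(x+y)-\varphi(x)\le\tfrac12\big(\varphi(x+2y)-\varphi(x)\big)+C\alpha|y|
\]
and iterate. It follows that $\varphi$ oscillates by at most $C\alpha h\log(R/h)$ on each horizontal disc of radius $h\ge R^4$ in $\Ba^-_{R/20}$.

In the exterior $B$ is harmonic, so it equals its radial mollifications. At a point of $\Ba^-_{R/50}$ with $h:=|x_3|\ge R^4$ we obtain
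\[
|B'|+h|\nabla B'|\lsim\alpha\log(R/h)+(\theta/h^3)^{1/2}\lsim\alpha\log(R/h).
\]
For $h\sim R$ we also have $|B_3-b|\lsim\alpha$. Integrating $\partial_3B_3=-\Div'B'$ gives $|B-be_3|\lsim\alpha\log^2(R/h)$ in $\Ba^-_{R/100}\cap\{|x_3|\ge R^4\}$. We average over $\Ba^-_{R/M}$. The layer $|x_3|\le R^4$ contributes at most $C_MR^3$, and \eqref{outer} follows.
\end{proof}

\begin{proposition}\label{apriori}
The bound \eqref{sup} holds. Moreover, there are $\gamma,c>0$ such that:
\begin{enumerate}
\item[(i)] $\|k_r*B(\cdot,0)-be_3\|_{L^\infty}\lsim r^{-\gamma}$ for $1\le r\le c\ell$;
\item[(ii)] for $1\le R\le cT$, the mean of $g$ over any cube of side $\min\{R,L\}$ in $\{0<x_3<2R\}$ is at most $C(b+R^{-\gamma})$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\gamma_2:=\gamma_1/200$. We claim that $a(h)\le h^{-\gamma_2}$ for $C\le h\le\ell/4$. Fix $M$ with $M^{\gamma_2}$ much larger than $\log^2M$. For $h\ge(\ell/8)^{1-\gamma_2}/M$ the claim follows from $a(h)\lsim(\ell/h)^3a(\ell/4)$ and Lemma \ref{start}. For smaller $h$ it follows by downward induction from \eqref{outer}, with $S^{1-\gamma_2}=Mh$.

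Testing $\Div B=0$ and $\nabla\times B=0$ in $\{x_3<0\}$ with $k_r$ times a cutoff in $x_3$ gives $|k_r*B(\cdot,0)-be_3|\lsim a(2r)$. This proves (i). If $R$ is at most a small multiple of $\ell$, then (ii) follows from \eqref{inner} with a fixed ratio of the radii, from \eqref{almost}, and from the bound on $q$. Otherwise $\ell=L\lsim R$. In that case the integral of $g$ over one period of a layer of thickness $L$ is at most $mL+E\lsim(b+L^{-1/2})L^3$, and $L\ge R^{2/3}$.

Finally, \eqref{EL} gives $(1+\sigma)\Delta\rho=2(1+\sigma)|\nabla_Au|^2-\rho(1-\rho)$. Together with \eqref{kato} this shows that $(|B|-\frac{1+\sigma}2(1-\rho))_+$ is subharmonic in the slab. It is bounded on $\{x_3=1\}$, because $q(3)\lsim1$, and by symmetry on $\{x_3=T-1\}$. By the maximum principle $B$ is bounded between these planes. Interior elliptic estimates for \eqref{EL} in a local Coulomb gauge then bound $\nabla_Au$.
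\end{proof}

\section{Upper bound}\label{secup}
The competitor is a stack of layers. We say that a pair on $Q_L\times(0,h)$ \emph{joins} two slices if its traces $(u,A')$ are gauge-equivalent to them. Its \emph{cost} is $\int e$. Layers with a common slice can be stacked, and a slice on $\{x_3=0\}$ can be continued to the exterior with energy $X(B_3)$. The result has $A,\nabla\times A\in L^2_{\rm loc}$, so it is admissible after a change of gauge.

A planar pair with $|u|=1$ and $\nabla_Au=0$ outside a disc will be called a \emph{profile}. Translates of profiles, repeated periodically, are superposed by multiplying the order parameters and adding the potentials. This is well defined up to gauge, since locally all but finitely many factors are pure gauge. A profile is moved with velocity $v$, with $x_3$ as time, by translating it and setting $A_3=-v\cdot A'$. Then $B'=vB_3$ and $(\nabla_Au)_3=-v\cdot\nabla_A'u$.

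\subsection{Construction with vortex lines}
We first turn an arbitrary system of lines into a Ginzburg--Landau configuration. The lines may collide. Equation \eqref{taubes} below spreads their flux so that no volume constraint has to be checked. It is a variant of Taubes' equation \cite{JT}, and a smooth form of partial balayage.

Let $\nu_0\ge0$ be smooth and radial, with integral $2\pi$ and support in $D_{c_0}$, for a small constant $c_0$. The model vortex is the singular profile $(x'/|x'|,A_0)$, where $A_0$ is the azimuthal field with curl $\nu_0$. Negative vortices are obtained by conjugation. Fix a smooth function $\beta$ with $\beta(w)=w/5$ for $w\le2$, $\beta'>0$ for $w<3$, and $\beta=1/2$ for $w\ge3$.

The data are a smooth function $0\le\omega\lsim1$ and two sources
\[
\nu^\pm=\sum_in_i^\pm\,\nu_0(\cdot-x_i^\pm),\qquad\int_{Q_L}\nu^\pm<\frac{L^2}2 .
\]
The multiplicities $n_i^\pm$ are positive integers, and the points need not be distinct. We also allow real multiplicities, provided that both sources are carried by one set of points with mutual distances at least one, and that $\nu^+-\nu^-$ has integer multiplicities. Let $w^\pm\ge0$ solve
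\begin{equation}\label{taubes}
-\Delta w^\pm+(1+\omega)\beta(w^\pm)=\nu^\pm\qquad\text{on }Q_L .
\end{equation}
The solution minimizes a coercive convex functional. The bound on $\int\nu^\pm$ implies $\beta'(w^\pm)\not\equiv0$, so the solution is unique and depends smoothly on the data. Let $(U,A_U)$ be the superposition of model vortices with curl $\nu^+-\nu^-$. The \emph{vortex state} with these data is
\[
u:=(1-w^+)_+(1-w^-)_+\,U,\qquad A':=A_U+\nabla^\perp(w^+-w^-).
\]
Its magnetic field is $B_3=(1+\omega)(\beta(w^+)-\beta(w^-))$.

\begin{lemma}\label{vortex}
Let $c_0$ be small in terms of the bound on $\omega$.
\begin{enumerate}
\item[(i)] Every vortex state obeys
\[
\int e_h\lsim\sum_{\pm,i}(n_i^\pm)^{1/2}+\int\Big[\nu^-+\omega^2+\big(\beta(w^+)+\beta(w^-)\big)|\nabla\omega|\Big].
\]
\item[(ii)] If $\nu^\pm\le\frac12(1+\omega)+\Div a$, then $\int|\nabla w^\pm|^2\lsim\int(\nu^\pm+|a|^2)$.
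\item[(iii)] Let the points move with velocities $v_i^\pm$, while $\omega$ and the integer multiplicities are fixed. Then $A_3$ can be chosen so that $\int_{Q_L}e_v\lsim\sum_{\pm,i}n_i^\pm|v_i^\pm|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The densities $e_h$ and $e_v$ are bounded by a constant times the sums of the corresponding densities for the data $(\nu^+,0)$ and $(\nu^-,0)$, with an additional term $C\beta(w^-)$ in $e_h$. Since $\int\beta(w^-)\le\int\nu^-$, it suffices to consider a single source $\nu$.

(i) If $n_i\ge1$, comparison with the Green function of $D_{\sqrt{n_i}}(x_i)$ gives
\begin{equation}\label{core}
w\ge n_i\Big(\log\frac1{2c_0}-C\Big)\ge3\qquad\text{on }D_{2c_0\sqrt{n_i}}(x_i).
\end{equation}
In particular $u=0$ wherever $\nabla_{A_U}U\ne0$. Moreover $\Delta w$ is bounded within distance $c_0$ of $\{w<3\}$. By Harnack's inequality and the gradient estimate, $|\nabla w|\lsim1$ on that set. Writing $\beta$ for $\beta(w)$, we have
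\[
e_h\lsim\beta'|\nabla w|^2+\beta(\tfrac12-\beta)+\omega^2 .
\]
Testing \eqref{taubes} with $\frac12-\beta$ gives $\int\beta(\frac12-\beta)\le\int\beta'|\nabla w|^2+\pi\sum_{n_i<1}n_i$. It remains to bound $\int|\nabla\beta(w)|$.

Dilate each term of $\nu$ with $n_i\ge1$ by the factor $\sqrt{n_i}$, preserving its integral. The solution $\tilde w$ for this source $\tilde\nu$ still obeys \eqref{core}. The difference $\nu-\tilde\nu$ has a nonnegative potential supported in the discs of \eqref{core}. Adding this potential to $\tilde w$ gives $w$, so $\beta(w)=\beta(\tilde w)$. We differentiate the equation for $\tilde w$ and test with the sign of the derivative. This yields
\[
\int|\nabla\beta(w)|\lsim\int\big(|\nabla\tilde\nu|+\beta|\nabla\omega|\big)\lsim\sum_i\sqrt{n_i}+\int\beta|\nabla\omega| .
\]

(ii) Test \eqref{taubes} with $w$, and use $(\frac12-\beta)w\lsim\beta$.

(iii) Let $\alpha:=(1+\omega)\beta(w)/w$, $\hat\alpha:=(1+\omega)\beta'(w)$ and $\nu_i:=n_i\nu_0(\cdot-x_i)$. Then $w=\sum w_i$, where $w_i>0$ solves $-\Delta w_i+\alpha w_i=\nu_i$. We define
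\[
z:=-\sum v_i\cdot\nabla w_i,\qquad a:=\sum v_i\cdot\nabla^\perp w_i ,
\]
and add $-a$ to the vertical potential of the moving model vortices. Denoting $\partial_3$ by a dot, we have $B'=\sum v_i\nu_i-\nabla\dot w+\nabla^\perp a$. Hence $\int e_v\lsim\mathcal Q(\dot w)$, where
\[
\mathcal Q(f):=\int\Big[\Big|\sum v_i\nu_i-\nabla f+\nabla^\perp a\Big|^2+\hat\alpha(f^2+a^2)\Big].
\]
The derivative of \eqref{taubes} in $x_3$ is the Euler--Lagrange equation of $\mathcal Q$. Therefore $\mathcal Q(\dot w)\le\mathcal Q(z)$. The identity $\nabla(v\cdot\nabla f)+\nabla^\perp(v\cdot\nabla^\perp f)=v\Delta f$ shows that the first integrand in $\mathcal Q(z)$ is
\[
\Big|\sum v_i\alpha w_i\Big|^2\le\alpha w\sum|v_i|^2\alpha w_i\lsim\sum|v_i|^2\alpha w_i .
\]
Where $\hat\alpha\ne0$ we have $w<3$ and $\alpha\sim1$. By \eqref{core} and Harnack's inequality we also have $|\nabla w_i|\lsim w_i$ there. So the second integrand obeys the same bound. Since $\int\alpha w_i=2\pi n_i$, the proof is complete.
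\end{proof}

\subsection{Joining a slice to a vortex state}
Consider a bounded slice and a grid. We attach vortices to it by the usual grid construction. Let $U:=u/|u|$ outside $Z$, and on the vertices and edges of pixels on which $\rho>1/2$. Choose unit values for $U$ at the other vertices. Along the other edges interpolate with $|\nabla_AU|$ constant and $\int|\nabla_AU|\le\pi$. On each pixel of $Z$ the degree $n$ of $U$ is bounded. We extend $U$ to the pixel as the $n$-th power of the model phase around its centre, times a factor which is uniformly Lipschitz in a gauge where $A$ is bounded on the pixel. We regard the centre as carrying $|n|$ vortices with the sign of $n$.

This defines $\nu^\pm$, and a potential $A_U$ such that $(U,A_U)$ is a superposition of model vortices. The difference $A'-A_U$ is bounded on $Z$, and bounded by $C|\nabla'_Au|$ elsewhere. We have
\begin{equation}\label{count}
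\int\big(\nu^++|A'-A_U|^2+|u-U|^2\big)\lsim m+P,\qquad\int\nu^-\lsim P .
\end{equation}
For the last bound, consider a pixel with $n<0$ which does not meet $\{\rho=1/2\}$. On it $\int B_3\le4\pi$ and $\int\frac12(1-\rho)\ge25$, so $\int e_h\gsim1$. The other pixels are counted by Lemma \ref{slice}.

\begin{lemma}\label{join}
There is $\delta_*>0$ with the following property. Consider a bounded slice, a grid of size $r$, and a large $h\ge r\log r$. Assume that $g_h$ has mean at most $\delta_*$ on every disc of radius $h$. Assign to each cell which contains vortices a point within distance $Cr$, so that distinct points are at least $r/2$ apart. Give each point the total degree of the cells assigned to it. Then the slice can be joined to the vortex state with these degrees and $\omega=0$, in a layer of thickness $h$, at cost at most
\[
C\Big[hP+m\Big(\frac hr+\frac{r^2}h+h^{1/3}\Big)\Big].
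\]
\end{lemma}
\begin{proof}
Throughout the construction, $\nu^\pm$ have mean at most $C\delta_*$ on discs of radius $h$.

\step{Step 1: passing to a vortex state.}
The field may exceed the critical value on large normal regions. We absorb the excess into $\omega$. Let $s_1:=h^{1/3}$, $G:=(B_3-\frac12)_++\nu^-$ and $\omega:=2k_{s_1}*G$. Then $\omega$ is bounded independently of $c_0$, and $\int G^2\lsim P$. For any position of the vortices,
\begin{equation}\label{omega}
\int\big(\omega^2+\beta(w^\pm)|\nabla\omega|\big)\lsim P+\frac{(m+P)^{1/2}P^{1/2}}{s_1}\lsim P+\frac m{s_1^2}.
\end{equation}
We have $\nu^-\le G$ and $\nu^+\le\frac12+G+\nabla'\times(A_U-A')$. Further, $G-\omega/2$ is the divergence of a field with squared $L^2$ norm at most $Cs_1^2P$. By Lemma \ref{vortex}(ii) and \eqref{count}, the squared $L^2$ distance between the slice and the vortex state with data $\omega,\nu^\pm$ is at most $C(m+s_1^2P)$. Both have $\int g_h\lsim m+P$. We interpolate $u$ and $A'$ linearly in a layer of thickness one, with $A_3=0$. The density $g$ in this layer is bounded by a constant times the two densities $g_h$ and the squared difference of the two pairs. Hence the cost is at most $C(m+hP)$.

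\step{Step 2: collecting the vortices.}
For each side $s$ in the dyadic subdivision, move the vortices along straight lines from the centre of their square of side $s$ to the centre of its parent. From the centres of the cells move them to the assigned points. For the step which starts at the scale $s$ we use a layer of thickness $h_s\sim h(s/r)^{3/2}$, with $\sum h_s=h/2$. By Lemma \ref{vortex}, \eqref{roots} and \eqref{omega}, the cost is at most
\[
C\sum_s\Big[h_s\Big(P+\frac ms+\frac m{s_1^2}\Big)+(m+P)\frac{s^2}{h_s}\Big]\lsim hP+m\Big(\frac hr+h^{1/3}+\frac{r^2}h\Big).
\]

\step{Step 3: removing $\omega$ and the pairs of opposite vortices.}
Let $\nu^0=\sum n_i^0\nu_0(\cdot-x_i)$ be the common part of $\nu^+$ and $\nu^-$. Then $n_i^0\lsim r^2$ and $\sum n_i^0\lsim P$. In the remaining thickness we decrease $\omega$ and $\nu^0$ linearly to zero, keeping $(U,A_U)$ fixed and $A_3=0$. The horizontal energy is estimated as in Step 2. For the vertical energy we need to bound $\mathcal Q_0(\dot w)$ for $w=w^\pm$, where $\mathcal Q_0(f):=\int(|\nabla f|^2+\hat\alpha f^2)$ and $\hat\alpha:=(1+\omega)\beta'(w)$.

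Let $\psi$ be the convolution of $\nu$ with the nonnegative, compactly supported potential of $\delta_0-k_h$. Then $-\Delta\psi=\nu-k_h*\nu$, and $\psi$ has mean at most $C\delta_*h^2$ on discs of radius $h$. For small $\delta_*$ the function $3+\psi$ is a strict supersolution of \eqref{taubes}, so $w\le3+\psi$. Testing \eqref{taubes} with a cutoff function, we see that $\beta(w)$ has mean at most $C(\delta_*+h^{-2})$ on these discs. Thus $\{w\le2\}$ fills at least half of each of them, and Poincar\'e's inequality gives $\int f^2\lsim h^2\mathcal Q_0(f)$.

The $\nu_0$-average of $f$ at $x_i$ and its mean over $D_r(x_i)$ differ by at most $C(\log r)^{1/2}\|\nabla f\|_{L^2(D_r(x_i))}$. Since $\sum(n_i^0)^2\lsim r^2P$,
\[
\Big|\int(\nu^0-\beta\omega)f\Big|\lsim P^{1/2}\big(\|f\|_{L^2}+r\log r\,\|\nabla f\|_{L^2}\big)\lsim hP^{1/2}\mathcal Q_0(f)^{1/2}.
\]
The function $-\Delta\dot w+\hat\alpha\dot w$ equals $\nu^0-\beta\omega$ times a constant of order $1/h$. Testing with $\dot w$ gives $\mathcal Q_0(\dot w)\lsim P$, which completes the proof.
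\end{proof}

\subsection{Construction near the surface}
\begin{proposition}\label{compare}
There are $c,C>0$ such that, for $b\le c$ and $C\le\tau\le cT$, with $r=r(\tau)$,
\begin{equation}\label{ode}
\int_0^\tau P(t)\,dt+X(\mu)-X(k_r*k_r*\mu)\le2\tau P(\tau)+Cm\tau\e(\tau).
\end{equation}
\end{proposition}
\begin{proof}
We write $P:=P(\tau)$, $\e:=\e(\tau)$ and $Y:=I(\tau)+\tau P$. We use four small constants $\eta\gg\delta_1\gg\delta_2\gg\delta_3$, each chosen in terms of the previous ones. Constants which depend on them are denoted by $C_*$. We write $o(1)$ for quantities which tend to zero when $b$, $1/\tau$ and $\tau/T$ tend to zero with these four constants fixed. By \eqref{scales}, the ratios $r/\tau$, $r/L$ and $1/(\e r)$ are $o(1)$. We call a term \emph{negligible}, and denote it by $\mathcal R$, if it is at most
\[
C\eta Y+C_*m\tau\e .
\]
We shall replace the minimizer on $\{x_3<\tau\}$ by a configuration whose cost and exterior energy add up to at most
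\begin{equation}\label{goal}
\tau P+\int_0^\tau K+X(k_r*k_r*\mu)+\mathcal R .
\end{equation}
By minimality this is at least $I(\tau)+X(\mu)$. Lemma \ref{equi} gives $I(\tau)\le2\int_0^\tau P(t)\,dt+Cm\tau\e$. Since mollification decreases $X$, we then obtain \eqref{ode} by taking $\eta$ small.

The construction uses five auxiliary layers, each of thickness $h:=\eta\tau$. The remaining thickness $\tau_1:=(1-5\eta)\tau$ is used for transport along straight lines.

\step{Step 1: making the slice dilute.}
The slice at depth $\tau$ is bounded by \eqref{sup}. Divide $Q_L$ into squares of side $d_0\sim\delta_3\min\{\tau,L\}$. The flux through each of them is $o(d_0^2)$. Indeed, by \eqref{sup} it changes by at most $C\lambda d_0^2$ between the depths $\tau-\lambda d_0$ and $\tau$. For each fixed $\lambda>0$, its mean over these depths is $o(d_0^2)$ by Proposition \ref{apriori}(ii).

Call a square dense if $\int g_h\ge\delta_2d_0^2$ on it. By \eqref{split} it then has $\int e_h\ge\delta_2d_0^2/2$. So the dense squares have total area at most $2P/\delta_2$. We modify the slice in three stages.
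\begin{itemize}
\item In thickness one, lower $u$ to zero on the dense squares, with a cutoff of width one around them.
\item In thickness $d_0$, change $B_3$ in each dense square linearly into a field with the same flux, equal to $\pm1/2$ on a concentric square and to zero elsewhere. The required change of $A'$ can be taken bounded by $Cd_0$, with zero tangential trace.
\item The rest of the square, cut along a slit, is simply connected, and there $A'=\nabla\theta$. In thickness one, raise $u$ to $\min\{1,d\}e^{i\theta}$, where $d$ is the distance to the boundary of this set.
\end{itemize}
We complete the first auxiliary layer by a constant extension. Its cost is at most $C(h+d_0/\delta_2)P$, which is negligible.

On each dense square, together with its collar, $\int g_h$ is now $o(d_0^2)$. Hence the new slice has $\int e_h=\int g_h-m\le P$. It is bounded, and $g_h$ has mean at most $C\delta_2$ on all discs of radius at least $d_0$. From now on we work with this slice.

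\step{Step 2: choice of the cross-sections.}
Take a grid of size $r$, and label its cells by their centres $p$. Let $F_p$ be $2\pi$ times the total degree in the cell, so that $\sum|F_p|\lsim m+P$ and $\sum(F_p)_-\lsim P$. In the second auxiliary layer we use Lemma \ref{join} to reach the vortex state with the fluxes $F_p$ at the points $p$. The cost is negligible.

The position of the grid is chosen as follows. Cover $\{\rho=1/2\}$ by at most $CP$ unit discs. By averaging over translations we can achieve two properties. First, at most $C_*P/r$ cells have their boundary within distance $1/\eta+3$ of one of these discs. Second,
\[
\sum_p\Big|F_p-\int_p(B_3+\nabla'\times j')\Big|\lsim\sum_p\int_{\partial p}\big(g_h+1_{\{\dist(\cdot,\{\rho\le1/2\})\le20\}}\big)\lsim\frac{m+P}r .
\]
With \eqref{split}, the second property implies that for any family of cells
\begin{equation}\label{negative}
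\sum2(F_p)_-\le\sum\int_pe_h+C\,\frac{m+P}r .
\end{equation}

Let $n_*:=\lceil\e^{-2}\rceil$ if $\tau\le b^{-7/2}$, and $n_*:=1$ otherwise. In both cases $n_*\lsim r^{8/5}$ and $n_*/r\lsim\tau\e$. A cell is \emph{regular} if
\begin{itemize}
\item[(a)] its boundary has distance larger than $1/\eta+2$ from $\{\rho\le1/2\}$,
\item[(b)] it meets at most $\delta_3r$ of the unit discs, and
\item[(c)] $|F_p|<2\pi n_*$.
\end{itemize}
If a cell obeys (b) and its boundary lies in $\{\rho<1/2\}$, then most of the cell lies in $Z$. Therefore at most $C_*(P/r+m/r^2)$ cells violate (a) or (b).

In a regular cell choose an integer $1\le i\le1/\eta$. Let $\zeta$ be a Lipschitz cutoff which equals one within distance $i$ of $\{\rho\le1/2\}$, and zero beyond distance $i+1$. Where $u=fe^{i\theta}$ with $f^2>1/2$, replace $f$ by $1-\zeta(1-f)$ and $A'$ by $\nabla\theta+\zeta(A'-\nabla\theta)$. The result extends to a bounded profile with flux $F_p$. In the transition zone its density $e_h$ is bounded by a constant times the old value of $|\nabla_A'u|^2+\rho(1-\rho)^2+\rho B_3^2$. If $i$ is chosen optimally in each cell, Lemma \ref{slice} shows that the total energy increases by at most $C\eta P$.

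By (b), this profile is pure gauge outside disjoint discs whose radii add up to at most $C\delta_3r/\eta$. The parts in these discs can be translated separately without changing the energy. So we may assume that the profile has radius at most $C\delta_3r/\eta$.

The \emph{standard profile} of degree $n$ has $B_3=\pm1/2$ and $u=0$ on a disc of area $4\pi|n|$. Outside this disc $A'$ is the gradient of the phase, and $|u|$ grows to one in a collar of width one. Its energy $\int e_h$ is at most $4\pi n_-+C|n|^{1/2}$. To a regular cell we assign the profile constructed above or the standard one, whichever has less energy.

\step{Step 3: the transport plan.}
We extend the flux lines of the minimizer to an auxiliary vector measure $\JJ$ on $Q_L\times[t_0,\tau+h]$, with $t_0$ from Lemma \ref{lines}. It is the sum of three parts.
\begin{itemize}
\item The field $J$ of the minimizer on $Q_L\times(t_0,\tau)$.
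\item A horizontal measure at depth $\tau$ which carries $J_3(\cdot,\tau)$ to the point vortices of the dilute slice. By the definitions of $J$ and $U$, the difference of these two measures is the curl of a sum of two fields. One is bounded by $Cd_0$ and lives on the dense squares and their collars. The other lives on $Z$ and has bounded integral on each pixel. So this part has mass at most $C(m+d_0P/\delta_2)$.
\item Segments of weight $2\pi$ from these vortices to the centres of their cells at depth $\tau+h$, oriented according to the sign.
\end{itemize}
Thus $\JJ$ carries $J_3(\cdot,t_0)$ to $\sum F_p\delta_p$ across the thickness $H:=\tau+h-t_0\in[\tau,(1+\eta)\tau]$. A positive segment has $\Cc_{\delta_1}$-cost at most $Cr^2/h$, and a negative one at most $C\delta_1h$. Lemma \ref{lines}, Proposition \ref{apriori}(ii) and Step 1 give
\begin{gather}
\int\Cc_{\delta_1}(\JJ)\le\int_0^\tau K+\mathcal R,\label{cost}\\
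|\JJ|\big(D_s(x')\times[t_0,t_0+s]\big)\lsim\delta_2s^3\qquad\text{for all }x'\text{ and }r\le s\le H.\label{carleson}
\end{gather}

Decompose $\JJ$. An arc is \emph{slow} if it runs from depth $t_0$ to depth $\tau+h$ with horizontal displacement at most $\delta_1H$. Let $\varsigma$ be the distribution of the initial points of the slow arcs. Let $R_p$ be $F_p$ minus the weight of the slow arcs ending at $p$. Then $0\le R_p\le F_p$ if $F_p\ge0$, and $R_p=F_p$ otherwise. The rest $\JJ^{\rm r}$ of $\JJ$ carries $J_3(\cdot,t_0)-\varsigma$ to $\sum R_p\delta_p$. Each arc of $\JJ^{\rm r}$ which crosses the layer forwards has cost at least $\delta_1^2H/2$, and $\sum|R_p|$ exceeds the weight of these arcs by at most $2\sum(F_p)_-$. By \eqref{length} and \eqref{cost},
\begin{equation}\label{rest}
\text{mass of }\JJ^{\rm r}\ \lsim\ \delta_1^{-2}(Y+C_*m\tau\e).
\end{equation}

A \emph{plan} is a measure on pairs $(p,d)$, with $d\in\R^2$, which gives weight $|F_p|$ to the source $p$. Its target is the distribution of $p+d$ on $Q_L$. We define a plan $\pi_0$ as follows. Follow each slow arc backwards, and spread the remaining weight $|R_p|$ with the kernel $k_{\delta_1H}$. Then add an independent displacement with density $k_r$. The target is
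\[
\lambda:=k_r*\Big(\varsigma+k_{\delta_1H}*\sum|R_p|\delta_p\Big),\qquad\text{and}\qquad\lambda\lsim\delta_2 .
\]
For the first term the bound follows from \eqref{carleson}, since each slow arc has length at least $r$ within distance $r$ of its initial point. For the second it follows from Step 1, since $\delta_1H\ge d_0$. The displacements of $\pi_0$ obey $|d|\le2\delta_1\tau$. By Jensen's inequality along the arcs,
\[
\int|d|^2d\pi_0\le2H\int\Cc_{\delta_1}(\JJ)+C\delta_1^2\tau^2P+Cr^2(m+P).
\]
Let $\pi_1$ minimize the cost $\psi(d):=|d|^2+\eta^{-2}(|d|-2\delta_1\tau)_+^2$ among all plans with target $\lambda$. Comparison with $\pi_0$ gives
\begin{equation}\label{plan}
\frac1{2\tau}\int\psi\,d\pi_1\le\int_0^\tau K+\mathcal R .
\end{equation}

The lines of $\pi_1$ stay apart, by Mather's shortening argument \cite[Chapter 8]{Vil}. Let $(p,d)$ and $(\tilde p,\tilde d)$ be in its support, with the sources lifted to $\R^2$ in any way. Let $s\in[\eta,1-\eta]$ and $z:=\tilde p+s\tilde d-p-sd$. Exchanging the endpoints produces the displacements $(1-s)\tilde d+sd+z$ and $(1-s)d+s\tilde d-z$, and cannot decrease the cost. Since $2\le D^2\psi\le C\eta^{-2}$,
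\[
\eta|d-\tilde d|^2\lsim\eta^{-2}\big(|z|\,|d-\tilde d|+|z|^2\big).
\]
Hence $|p-\tilde p|\le|z|+|d-\tilde d|\lsim\eta^{-3}|z|$, and
\begin{equation}\label{apart}
|z|\gsim\eta^3r\qquad\text{if }p\ne\tilde p .
\end{equation}

\step{Step 4: exterior energy of the target.}
Let $\lambda_i^-$ be the part of $\lambda$ which $\pi_i$ reaches from the sources with $F_p<0$. We claim that
\begin{equation}\label{target}
X\big(k_r*(\lambda-2\lambda_1^-)\big)\le X(\bar\mu)+\mathcal R,\qquad\text{where }\bar\mu:=k_r*k_r*\mu .
\end{equation}
The difference of the two arguments of $X$ is $f_1+f_2+f_3$, with
\begin{align*}
f_1&:=k_r*k_r*(J_3(\cdot,t_0)-\mu),\\
f_2&:=k_r*k_r*\Big(k_{\delta_1H}*\sum R_p\delta_p-J_3(\cdot,t_0)+\varsigma\Big),\\
f_3&:=2k_r*(\lambda_0^--\lambda_1^-).
\end{align*}
Let $\Psi_0:=(-\Delta)^{-1/2}(\bar\mu-b)$. It suffices to show that $|\int f_i\Psi_0|$ and $\|f_i\|_{H^{-1/2}}^2$ are negligible. We have $\nabla\Psi_0=k_r*k_r*B'(\cdot,0)$. By Proposition \ref{apriori}(i), $\|\nabla\Psi_0\|_{L^\infty}$ and $\|\bar\mu-b\|_{L^\infty}$ are $o(1)$.

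By Lemma \ref{lines}, the squared norms of $f_1$ in $H^{-1}$, $H^{-1/2}$ and $L^2$ are at most $CY$, $CY/r$ and $CY/r^2$. Testing $\bar\mu=k_r*k_r*J_3(\cdot,t_0)-f_1$ with $\bar\mu-b$ gives $\|\nabla\Psi_0\|_{L^2}^2=\|\bar\mu-b\|_{L^2}^2=o(m+Y)$. Hence $\int f_1\Psi_0=o(m+Y)$.

For a periodic function $\Psi$ let $\tilde\Psi(\cdot,t):=k_{\delta_1(t-t_0)}*k_r*k_r*\Psi$. Then $\int f_2\Psi=\int\nabla\tilde\Psi\cdot d\JJ^{\rm r}$. For $\Psi=\Psi_0$ the integrand is $o(1)$, and we use \eqref{rest}. For general $\Psi$, divide the layer into dyadic boxes of size $s\sim r+t-t_0$. On such a box $|\nabla\tilde\Psi|$ is at most $C(\delta_1)/s$ times the $L^2$ mean oscillation of $\Psi$ on a disc of radius $Cs$. With \eqref{carleson} we get
\[
\int|\nabla\tilde\Psi|^2d|\JJ|\le C(\delta_1)\delta_2\sum_s\frac1s\avg_{|y|\le Cs}\|\Psi(\cdot+y)-\Psi\|_{L^2}^2\le C(\delta_1)\delta_2\|\Psi\|_{H^{1/2}}^2 .
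\]
By Cauchy--Schwarz and \eqref{rest}, $\|f_2\|_{H^{-1/2}}^2$ is negligible.

The densities $\lambda_0^-$ and $\lambda_1^-$ are bounded by $C\delta_2$, and have the same integral, which is at most $CP$. Coupling them through their sources, we see that their quadratic Wasserstein distance obeys $\mathcal W^2\lsim\tau(Y+C_*m\tau\e)$. Thus $|\int f_3\Psi_0|\le o(1)P^{1/2}\mathcal W$. Loeper's inequality \cite{Loe} states that the $H^{-1}$ distance of two densities bounded by $M$ is at most $M^{1/2}$ times their Wasserstein distance. It gives
\[
\|f_3\|_{H^{-1/2}}^2\le\|f_3\|_{L^2}\|f_3\|_{H^{-1}}\lsim\delta_2P^{1/2}\mathcal W .
\]
Both terms are negligible, and \eqref{target} is proved.

\step{Step 5: random tubes.}
Divide the $|F_p|/2\pi$ vortices at $p$ into packets. If there are fewer than $n_*$, they form one packet. Otherwise each packet contains between $n_*$ and $2n_*$ of them. Let $\hat d$ be a point of $\eta^4r\Z^2$ closest to $d$. Order the part of $\pi_1$ with source $p$ according to the value of $\hat d$, and cut it into consecutive portions whose weights are the moduli of the fluxes of the packets. Each packet draws a displacement $d$ from its normalized portion, independently of the others.

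Packets with the same $(p,\hat d)$ form a \emph{tube}. We denote the signed degrees of the tubes by $n_l$ and their displacements by $\hat d_l$. The plan gives weight at most $C\delta_2r^2$ to each pair $(p,\hat d)$, and at most two portions are only partly contained in this weight. Therefore $|n_l|\lsim\delta_2r^2+n_*\lsim\delta_2r^2$. A tube follows the line $p+s\hat d$, $s\in[0,1]$, at constant speed over the thickness $\tau_1$. For $s\in[\eta,1-\eta]$, distinct tubes are at least $\eta^5r$ apart. This follows from \eqref{apart} if their sources differ, and from the spacing of the lattice otherwise.

A regular cell produces at most one tube, to which we give the profile of Step 2. All other tubes get standard profiles. For these other tubes
\begin{equation}\label{other}
\sum|n_l|^{1/2}\le\eta P+C_*m\e .
\end{equation}
Indeed, if $\tau\le b^{-7/2}$, the sum is at most $C(m+P)\e+C_*\e^{-1}(P/r+m/r^2)$. If $\tau>b^{-7/2}$, there are at most $C_*L^2/r^2=C_*m\e^2$ tubes, because they are separated, and we use Cauchy--Schwarz. Let $e_l$ be the energy of the profile of the tube $l$. From Step 2, \eqref{negative}, \eqref{other} and \eqref{roots} we obtain
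\begin{equation}\label{walls}
\sum_le_l\le(1+C\eta)P+C_*m\e,\qquad\sum_l|n_l|^{1/2}\le CP+C_*m\e,\qquad e_l\lsim|n_l| .
\end{equation}
By \eqref{plan} and the definition of $\psi$,
\begin{equation}\label{kinetic}
\mathbb E\sum_l\frac{\pi|n_l||\hat d_l|^2}{\tau}\le\int_0^\tau K+\mathcal R,\qquad
\mathbb E\sum_{|\hat d_l|>5\delta_1\tau}\frac{|n_l||\hat d_l|^2}\tau\lsim\eta^2(Y+C_*m\tau\e).
\end{equation}

For $s\le\eta$ and for $s\ge1-\eta$ we realize the tubes as vortex states with $\omega=0$. These two stretches have thickness $\eta\tau_1$ each. By Lemma \ref{vortex}, \eqref{walls} and \eqref{kinetic}, their expected cost is negligible.

For $s\in[\eta,1-\eta]$ we move the profiles rigidly. Their radii are much smaller than $\eta^5r$. So they are disjoint, and they form bounded slices with $\avg g_h\le\delta_*$ on discs of radius $h$. At $s=\eta$ and at $s=1-\eta$ we insert the third and the fourth auxiliary layer. These are given by Lemma \ref{join}, with a grid of size $\eta^5r/10$ and with the centres of the profiles as the assigned points. Their cost is negligible.

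For each profile, $\int(B_3^2+\frac14(1-\rho)^2)\le2\pi|n_l|+e_l$ and $\int(B_3-\frac12(1-\rho))^2\le e_l$. Hence $\int B_3^2\le(1+\eta)\pi|n_l|+Ce_l/\eta$. The rigid motion therefore costs at most
\[
\tau\sum_le_l+\sum_l\frac{|\hat d_l|^2}{\tau_1}\Big((1+\eta)\pi|n_l|+\frac C\eta e_l\Big).
\]
The term with $e_l/\eta$ has negligible expectation. For $|\hat d_l|\le5\delta_1\tau$ this follows from $\delta_1\le\eta$, and for the other tubes from $e_l\lsim|n_l|$ and \eqref{kinetic}. Thus the expected cost of all the layers constructed so far is at most $\tau P+\int_0^\tau K+\mathcal R$.

\step{Step 6: the last layer.}
Each vortex of a packet with data $(p,d)$ draws a final position with density $k_r(\cdot-p-d)$, independently of the others. This position is within distance $2r$ of the end of its tube. In the fifth auxiliary layer we reach it by reversing Step 2 of Lemma \ref{join}. The vortex passes through the centres of the squares of the subdivision which contain its final position, from the cell down to the pixel. It then moves to that position in thickness one. At the scale $s$ a tube has split into at most $C(r/s)^2$ groups. By Lemma \ref{vortex} the cost is at most
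\[
C\sum_s\Big[h_s\Big(P+\frac rs\sum_l|n_l|^{1/2}\Big)+(m+P)\frac{s^2}{h_s}\Big]+C(m+P),
\]
which is negligible.

Let $\nu=\nu^+-\nu^-$ be the final source. Its expectation is a mollification of $k_r*(\lambda-2\lambda_1^-)$. By independence, its variance in $H^{-1/2}$ is at most $C(m+P)(n_*/r+1)$. Here the first term comes from the packets and the second from the individual vortices. With \eqref{target} we get $\mathbb EX(\nu)\le X(\bar\mu)+\mathcal R$. The actual surface field is $B_3=\nu+\Delta(w^+-w^-)$, and
\[
X(B_3)-X(\nu)\le\|B_3+\nu-2b\|_{L^2}\|\nabla(w^+-w^-)\|_{L^2}.
\]
Since $\int B_3^2\lsim m+P$, it remains to prove that
\begin{equation}\label{last}
\mathbb E\int\big((\nu^\pm)^2+|\nabla w^\pm|^2\big)\lsim m+P .
\end{equation}

Fix a sign and subdivide $Q_L$ dyadically. Consider the maximal squares $Q$ in which the number $n_Q$ of vortices of this sign obeys $2\pi n_Q>|Q|/10$. They contain all these vortices, their sides $s_Q$ are larger than one, and $2\pi n_Q\le|Q|/2$. Replacing the vortices in each $Q$ by their mean density, we find $\nu^\pm\le\frac12+\Div a$ with $\int|a|^2\lsim\sum s_Q^2n_Q^2\lsim\sum n_Qs_Q^4$. The last sum also bounds $\int(\nu^\pm)^2$. By Lemma \ref{vortex}(ii) it suffices to show that $\mathbb Es_Q^4\lsim1$, where $Q$ is the maximal square containing a given vortex.

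Condition on the position of this vortex and on the displacement of its packet. Consider the dyadic square of side $s\ge1$ which contains it. Given the displacement of any packet, the number of its remaining vortices in this square is binomial, with mean at most $Cn_*\min\{1,s^2/r^2\}\lsim s^{8/5}$. The expectations of these numbers for the other packets add up to at most $C\delta_2s^2$, because $\lambda\lsim\delta_2$. By independence, the total number $N$ of vortices in the square satisfies
\[
\mathbb E\exp(s^{-8/5}N)\le C\exp(C\delta_2s^{2/5}).
\]
Thus $s_Q=s$ has probability at most $C\exp(-cs^{2/5})$, which proves \eqref{last}.

The expected total energy is therefore bounded by \eqref{goal}. Some realization obeys the same bound, and the proof is complete.
\end{proof}

\subsection{Proof of the upper bound}
\begin{theorem}\label{upper}
Under the assumptions of Theorem \ref{main}, the estimates \eqref{U1} and \eqref{U2} hold.
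\end{theorem}
\begin{proof}
Let $y(\tau):=\int_0^\tau P$. By \eqref{ode}, $(\tau^{-1/2}y)'\ge-Cm\e(\tau)\tau^{-1/2}$ on $[C,cT]$. The function $t^{4/7}\e(t)$ is nonincreasing, and $4/7>1/2$. Integrating from $\tau$ to $cT$ and using \eqref{Eglob}, we obtain
\[
\tau^{-1/2}y(\tau)\lsim mT^{1/2}\e(T)+m\int_\tau^\infty\e(t)t^{-1/2}dt\lsim m\tau^{1/2}\e(\tau).
\]
With Lemma \ref{equi} this gives \eqref{U1} on $[C,cT]$. The remaining values of $t$ follow from the monotonicity of $I$ and from \eqref{Eglob}.

Let $X_t$ be the part of $X(\mu)$ which comes from the frequencies $|\xi|\ge1/r(t)$. For $2C\le t\le cT$ choose $\tau\in(t/2,t)$ with $P(\tau)\lsim m\e(t)$. On these frequencies $1-\hat k(r(\tau)\xi)^4\gsim1$, so \eqref{ode} gives $X_t\lsim mt\e(t)$. For $t\ge cT$ the same bound follows from \eqref{Eglob}. Summing over frequency shells, we find
\[
\|\mu_{r(t)}-b\|_{L^2}^2\lsim\sum_{i\ge0}\frac{X_{2^it}}{r(2^it)}\lsim m\sum_{i\ge0}\e(2^it)^{1/2}\lsim mt^{-2/7}.
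\]
Adding $b^2L^2=bm$ and using \eqref{scales} proves \eqref{U2}.
\end{proof}

\end{document}
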